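# The area law without localisation, and a Widom formula for all ergodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the area law for the entanglement entropy of free fermions in the Anderson model on $\mathbb Z^d$, in every dimension, at every nonzero disorder, and for almost every Fermi energy. No localisation is assumed. The main step is a sub-ballistic bound $t^{2-\delta}$ on the mean square displacement, valid for all times. For an arbitrary ergodic potential we then compute the coefficient of $L^{d-1}\log L$ in the entropy: it is proportional to the flux of the asymptotic velocity at the Fermi energy. In one dimension the coefficient is $1/3$ for almost every energy where the Lyapunov exponent vanishes, and the entropy is bounded in probability where the exponent is positive.

## 1. Introduction

Let $H=\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $\Delta$ is the adjacency operator and $V$ is a real ergodic potential, possibly unbounded. Put $P_E=1_{(-\infty,E]}(H)$ and $G=G(z)=(H-z)^{-1}$. The entanglement entropy of a finite set $\Lambda$, with indicator $\chi$, is
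$$S_\Lambda(E)=\operatorname{tr}h(\chi P_E\chi),\qquad h(x)=-x\log x-(1-x)\log(1-x).$$
We write $|\partial\Lambda|$ for the number of edges leaving $\Lambda$, $X_j$ for the position operators, and $A_j=i[H,X_j]$.

### Previous results

The *area law* $\mathbf E S_\Lambda\sim cL^{d-1}$, for cubes of side $L$, was proved by Pastur–Slavin [PSl] and Elgart–Pastur–Shcherbina [EPS] when $\mathbf E|P_E(x,y)|$ decays exponentially. This covers spectral gaps and the strongly localised regime. Pastur and Shamis [PS1] verified the hypothesis for several deterministic localised models. Potter [Po] predicted an area law in diffusive metals on physical grounds.

The *enhanced area law* $S_\Lambda\sim cL^{d-1}\log L$, with $c$ given by Widom's formula, is known for translation-invariant systems [GK, So, LSS] and for periodic operators on the line [PfS]. The order of growth survives compactly supported perturbations [MS], and a logarithmic lower bound holds at the critical energies of the random dimer model [MPS]. To my knowledge the asymptotics were unknown for general periodic potentials in $d\ge2$, and for quasi-periodic potentials in the absolutely continuous regime even in $d=1$.

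The November 2026 survey [PS2] lists three open questions. Do substantially weaker assumptions give the area law? Does the area law imply strong localisation? Which spectral characteristic governs the transition between the two laws? We answer all three.

For transport, Simon [Si2] excluded ballistic motion when the spectrum is pure point. In the weakly disordered Anderson model, diffusion is known up to finite times depending on the disorder [ESY, BDH]. I know of no earlier all-time improvement of the ballistic bound $t^2$ for that model outside the localised regime. A recent preprint claims absolutely continuous spectrum for $d\ge3$ (see the account in [X, Appendix B]); we do not use it.

### New results

**Theorem 1 (Anderson model).** *Let $d\ge1$ and $W>0$. Let the $V(x)$ be i.i.d., with a density that lies between two positive constants on $I=[0,W]$ and vanishes elsewhere.*

*(a) For each compact interval $J\subset(-2d,2d+W)$ there is $\delta>0$ such that, for $0<\eta\le1$, $t\in\mathbb R$ and smooth $f$ supported in $J$,*
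$$\int_J\mathbf E\big\||X|G(E+i\eta)\delta_0\big\|^2dE\le C\eta^{-3+\delta},\qquad \mathbf E\big\||X|e^{-itH}f(H)\delta_0\big\|^2\le C_f(1+|t|)^{2-\delta}.$$

*(b) For almost every $E$ in the spectrum $[-2d,2d+W]$ there is $C(E)<\infty$ such that*
$$\mathbf E S_\Lambda(E)\le C(E)\,|\partial\Lambda|\quad\text{for every finite }\Lambda\subset\mathbb Z^d.$$
*For cubes of side $L$, $L^{1-d}\,\mathbf ES_\Lambda(E)$ converges to a positive limit.*

For a general ergodic potential, let $\mathcal T(B)=\mathbf E\,B(0,0)$ be the trace per unit volume. The asymptotic velocity
$$Q=\lim_{T\to\infty}\frac1T\int_0^Te^{itH}Ae^{-itH}dt$$
always exists (§4.1). Define the *ballistic flux* in the direction $v\in\mathbb R^d$ by
$$F_E(v)=\frac{d}{dE}\,\mathcal T\big(|v\cdot Q|\,P_E\big).$$

**Theorem 2 (Widom formula).** *For every ergodic potential and almost every $E$ the following holds. If $\Gamma\subset\mathbb R^d$ is a bounded Lipschitz domain with outer normal $\mathbf n$, and $\Lambda=L\Gamma\cap\mathbb Z^d$, then*
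$$\frac{S_\Lambda(E)}{L^{d-1}\log L}\longrightarrow\frac\pi6\int_{\partial\Gamma}F_E(\mathbf n)\,d\sigma\qquad\text{in }L^1(\mathbf P).$$
*Moreover, $F_E=0$ for almost every $E$ outside the essential support of the absolutely continuous spectrum.*

For periodic $V$, $Q$ is the group velocity of the Bloch bands (cf. [AK]). The limit is then Widom's expression $\frac1{12}(2\pi)^{1-d}\iint|\mathbf n\cdot\mathbf n_F|$, integrated over $\partial\Gamma$ and over the Fermi surface, whose normal is $\mathbf n_F$.

**Theorem 3 (one dimension).** *Let $d=1$ and $\Lambda=\{1,\dots,L\}$, and let $\gamma$ be the Lyapunov exponent. In (a) and (b), $V$ is any bounded ergodic potential.*

*(a) For almost every $E$ with $\gamma(E)=0$, $S_\Lambda(E)/\log L\to\frac13$ in $L^1(\mathbf P)$.*

*(b) For every $E$ with $\gamma(E)>0$, $S_\Lambda(E)$ is bounded in probability as $L\to\infty$.*

*(c) Let $V(n)=\lambda\tan\pi(\omega+n\alpha)$, with $\lambda>0$ and $\beta=\limsup_n n^{-1}\log(1/\operatorname{dist}(n\alpha,\mathbb Z))<\infty$. Then $\mathbf ES_\Lambda(E)$ has a finite positive limit for every $E$.*

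In (c) the spectrum in $\{\gamma<\beta\}$ is almost surely purely singular continuous [JL]. So the area law does not imply localisation.

We do not prove a diffusive bound, and we do not treat the exceptional null sets of energies. Theorem 1 uses the stated assumption on the density.

**Method.** Changing $V(0)$ multiplies the outgoing wave $G\delta_0$ and the incoming wave $G^*\delta_0$ by complex conjugate factors. Ballistic motion would force a rigid phase relation between them. Quantifying this conflict gives a fixed gain over the ballistic bound at every scale, and hence Theorem 1. For Theorem 2, an upper bound on a trace norm meets a Hilbert–Schmidt computation, and their equality determines all higher moments.

One-site resampling is standard in localisation theory [AW]. Lemma 3 is a version of Wegner's lower bound [We]. The moment computation in §4.4 follows the pattern of [FP].

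## 2. Entropy and the resolvent

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms. Let $\mathcal A$ be the algebra of essentially bounded covariant random operators. On $\mathcal A$, $\mathcal T$ is a tracial state, with norm $\|B\|_{\mathcal T}^2=\mathcal T(B^*B)=\mathbf E\|B\delta_0\|^2$.

Put $\alpha_\xi(B)=e^{-i\xi\cdot X}Be^{i\xi\cdot X}$. The averages of $\alpha_\xi(B)$ against Fejér kernels, called *Fejér means*, have finite range and norm at most $\|B\|$. They converge to $B$ in $\|\cdot\|_{\mathcal T}$, and they are self-adjoint if $B$ is.

For $|s|\le1$ let $\varphi(s)=h\big(\frac12(1+\sqrt{1-s^2})\big)$. Then $\varphi$ is even, $\varphi(s)=o(s)$ at $0$, and $\varphi'(\operatorname{sech}t)=t/\sinh t\le1$. Put $\mathcal S(K)=\frac12\operatorname{tr}\varphi(K)$ for self-adjoint trace-class contractions $K$. Mirsky's inequality for singular values gives
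$$|\mathcal S(K)-\mathcal S(K')|\le\|K-K'\|_1.\tag{2.1}$$

Let $K_0=i[\chi,1-2P_E]$. This operator is block off-diagonal, and $\chi K_0^2\chi=4\chi P_E\chi(1-\chi P_E\chi)$. Hence $S_\Lambda(E)=\mathcal S(K_0)$. A fixed $E$ is almost surely not an eigenvalue [DS], so $K_0$ is the strong limit as $\varepsilon\to0$ of
$$K_\varepsilon=i\Big[\chi,\frac2\pi\arctan\frac{H-E}\varepsilon\Big]=\frac2\pi\int_\varepsilon^\infty i[\chi,\operatorname{Re}G(E+i\eta)]\,d\eta.\tag{2.2}$$
Since $[\chi,G]=G[H,\chi]G$ and $\|[\chi,B]\|\le\|B\|$,
$$\operatorname{rank}[\chi,G]\le2|\partial\Lambda|,\qquad\|[\chi,G]\|_1\le2|\partial\Lambda|\min(\eta^{-1},\eta^{-2}).\tag{2.3}$$
For $B\in\mathcal A$,
$$\mathbf E\|[\chi,B]\|_2^2=\sum_rn_\Lambda(r)\,\mathbf E|B(r,0)|^2,\tag{2.4}$$
where $n_\Lambda(r)=\#\{x:\chi(x+r)\ne\chi(x)\}\le\min(C|r||\partial\Lambda|,\,2|\Lambda|)$.

**Lemma 1.** *Suppose that*
$$\Xi(E)=\int_0^1\Big(\sum_r|r|\,\mathbf E|G(E+i\eta)(r,0)|^2\Big)^{1/2}d\eta<\infty.$$
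*Then $\mathbf ES_\Lambda(E)\le C(1+\Xi(E))|\partial\Lambda|$ for all finite $\Lambda$. For cubes, $L^{1-d}\mathbf ES_\Lambda(E)$ converges, and the limit is positive if $0<\mathcal T(P_E)<1$.*

*Proof.* Use $\|Z\|_1\le(\operatorname{rank}Z)^{1/2}\|Z\|_2$ and (2.1)–(2.4). This gives the bound. It also gives $\mathbf E\|K_0-K_\varepsilon\|_1/|\partial\Lambda|\to0$ as $\varepsilon\to0$, uniformly in $\Lambda$.

The operator $[\chi,\alpha_\xi(G)-G]$ has rank at most $4|\partial\Lambda|$ and norm at most $C|\xi|\eta^{-2}$. So, at the cost of an arbitrarily small multiple of $|\partial\Lambda|$, we may replace the function of $H$ in (2.2) by a Fejér mean $B$. Since $[\chi,B]$ has rank $O(|\partial\Lambda|)$, we may then replace $\varphi$ by a polynomial $p$ with $p(0)=0$.

Now $\mathbf E\,p(i[\chi,B])(x,x)$ depends only on the shape of $\Lambda$ within a fixed distance of $x$, and vanishes far from the boundary. Summing over $x$ proves convergence for cubes.

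Finally, $h(x)\ge x(1-x)$ gives $S_\Lambda\ge\frac12\|[\chi,P_E]\|_2^2$. A nontrivial projection commuting with $H$ is not diagonal, and $n_\Lambda(r)\ge L^{d-1}$ for $r\neq0$. So (2.4) gives positivity. ∎

## 3. Proof of Theorem 1

Fix a compact interval $J'\subset(-2d,2d+W)$ containing $J$ in its interior. Let $z=E+i\eta$, with $E\in J'$ and $0<\eta\le1$. Constants depend only on $d$, $J'$ and the law of $V(0)$.

Put $u_y=G\delta_y$. We have $G(y,y)=(V(y)-a_y)^{-1}$, where $\operatorname{Im}a_y>0$ and $a_y$ does not depend on $V(y)$. Let
$$\theta_y=\int_I\operatorname{Im}G(y,y)\,dV(y)\in(0,\pi)$$
be the angle that $I$ subtends at $a_y$. Write $v=V(0)$ and $m=G(0,0)$. The Schur complement formula gives
$$G=G^\circ+m\,\psi\psi^{\mathsf T},\qquad u_0=m\psi,\qquad\psi(0)=1,\tag{3.1}$$
where $G^\circ$ is the resolvent with the origin deleted. Neither $G^\circ$ nor $\psi$ depends on $v$.

Left and right multiplication by $H$ are commuting bounded self-adjoint operators on $L^2(\mathcal A,\mathcal T)$. For continuous $k(s,t)$, let $k[A_j]$ be the result of applying their joint functional calculus to $A_j$. Thus $k=f_1\otimes f_2$ gives $f_1(H)A_jf_2(H)$. There is a finite measure $\rho$, the current–current measure, with
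$$\sum_j\mathbf E\|k[A_j]\delta_0\|^2=\int|k|^2d\rho.$$
Since $H^{\mathsf T}=H$ and $A_j^{\mathsf T}=-A_j$,
$$k[A_j](0,0)=0\quad\text{almost surely, if }k(s,t)=k(t,s).\tag{3.2}$$
This is clear for $k=f_1\otimes f_2+f_2\otimes f_1$, and it follows in general by approximation.

Put
$$R(s)=|s-z|^{-2},\qquad\Theta(s,t)=\frac{(s-t)^2}{(s-t)^2+4\eta^2}.$$
Because $X_ju_0=-iGA_jG\delta_0$,
$$\mathcal M:=\mathbf E\||X|u_0\|^2=\int R(s)R(t)\,d\rho.$$
We will bound $\mathcal M$ by
$$\mathcal D:=\int R(s)R(t)\,\Theta(s,t)\,d\rho,$$
whose integrand vanishes on the diagonal $s=t$.

### 3.1 Scattering at one site

**Lemma 2.** $\mathbf E\big[\theta_0^2\,\||X|u_0\|^2\big]\le C\mathcal D$.

*Proof.* Fix $j$ and write $X=X_j$, $A=A_j$, $u=u_0$. The complex conjugate of $u$ is $\bar u=G^*\delta_0$. The unitary $U=1+2i\eta G$ satisfies $U\bar u=u$. Define
$$e=Xu-U^2X\bar u,\qquad\epsilon=|\langle u,Xu\rangle|/\|u\|.$$
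We first show that
$$\mathbf E\|e\|^2\le16\mathcal D,\qquad\mathbf E\epsilon^2\le2\mathcal D.\tag{3.3}$$

Measure $s,t$ from $E$, and put $r(s)=(s-i\eta)^{-1}$ and $b=r/\bar r$. Then $e=-ik[A]\delta_0$ with $k=r(s)\bar r(t)(b(t)-b(s))$. The first bound follows from
$$|b(s)-b(t)|^2=4\eta^2(s-t)^2R(s)R(t)\le16\,\Theta.$$

Next, $\langle u,Xu\rangle=-ik_1[A](0,0)$ with $k_1=R(s)r(t)$. The function
$$k_1-\frac{R(s)(t-s)}{s^2+t^2+2\eta^2}=R(s)R(t)\Big(i\eta+\frac{sR(s)+tR(t)}{R(s)+R(t)}\Big)$$
is symmetric. By (3.2), $\langle u,Xu\rangle=-i\langle u,k_2[A]\delta_0\rangle$ with $k_2=r(s)(t-s)/(s^2+t^2+2\eta^2)$. Since $|k_2|^2\le2R(s)R(t)\Theta$, this proves (3.3).

Let $\Pi$ be the orthogonal projection onto $\bar\psi$, and put $U_*=U(1-\Pi)$. By (3.1), $U_*$ does not depend on $v$. We have $U^2-U_*^2=U\Pi U+U_*U\Pi$, and
$$\|\Pi X\bar u\|=\epsilon,\qquad\|\Pi UX\bar u\|=\frac{|\langle u,U^2X\bar u\rangle|}{\|u\|}\le\epsilon+\|e\|.$$
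The vectors $f_1=X\psi$ and $f_2=U_*^2X\bar\psi$ do not depend on $v$, and therefore satisfy
$$\|mf_1-\bar mf_2\|\le2\|e\|+2\epsilon\quad\text{for every }v.\tag{3.4}$$

Now $\frac d{dv}\arg m=-|m|^2\operatorname{Im}a_0$. So under the measure $|m|^2dv$ on $I$, the variable $\arg m$ is uniformly distributed on an interval of length $\theta_0$. The variance of $e^{2i\arg m}$ under the normalised measure is $1-(\sin\theta_0/\theta_0)^2\ge c\theta_0^2$. Hence
$$\int_I\|mf_1-\bar mf_2\|^2dv=\int_I|m|^2\|e^{2i\arg m}f_1-f_2\|^2dv\ge c\theta_0^2\int_I\|Xu\|^2dv.$$
Take expectations, use (3.3) and (3.4), and sum over $j$. ∎

### 3.2 Some site scatters strongly

We write $\mathbf E_B$ and $\mathbf P_B$ for averaging over the potential in $B$, with the rest frozen. The compression of $G$ to a cube $B$ is $T^{-1}$, where
$$T=H_B-z-\Sigma.\tag{3.5}$$
Here $\operatorname{Im}\Sigma\ge0$, and $\Sigma$ is supported on the inner boundary of $B$ and is independent of $V|_B$.

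**Lemma 3.** *There is a cube $B_0\ni0$, independent of $z$, such that $\sum_{y\in B_0}\mathbf E_{B_0}\theta_y\ge c$ for every exterior potential.*

*Proof.* For a matrix $T$ with $\operatorname{Im}T<0$, let $\operatorname{Arg}T$ be the sum of the arguments, taken in $(-\pi,0)$, of its eigenvalues. This is a continuous branch of $\arg\det T$ on a convex set. Diagonal blocks and Schur complements of such matrices again have negative imaginary part. By continuity, $\operatorname{Arg}$ is additive over a block and its Schur complement.

Take (3.5) on a cube $B_0$ with interior $B_1$. Then
$$|\operatorname{Arg}T-\operatorname{Arg}(H_{B_1}-z)|\le\pi|B_0\setminus B_1|.$$
Choose $\varepsilon<W/4$ with $J'\subset(-2d+\varepsilon,2d+W-\varepsilon)$. Let $T^-$ and $T^+$ correspond to potentials on $B_0$ with values in $[0,\varepsilon]$ and $[W-\varepsilon,W]$, respectively. If $e_k$ are the eigenvalues of $\Delta_{B_1}$, the min–max principle gives
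$$\operatorname{Arg}T^+-\operatorname{Arg}T^-\ge\sum_k\big[\arg(e_k+W-\varepsilon-z)-\arg(e_k+\varepsilon-z)\big]-2\pi|B_0\setminus B_1|.$$
Every summand is nonnegative. It is at least $\arctan(W/2)$ if $e_k\in[E-W+\varepsilon,E-\varepsilon]$. For large cubes this condition holds for a fixed positive fraction of the $k$, uniformly in $E\in J'$. Fix $B_0$ so large that the right side is at least $1$.

Pass from $T^-$ to $T^+$ one site at a time. Since $\partial\operatorname{Arg}T/\partial V(y)=\operatorname{Im}G(y,y)$, the increment at $y$ is at most $\theta_y$, evaluated at the current configuration. Choose the initial and final values independently and uniformly in their intervals. Each intermediate configuration then has bounded density with respect to $\mathbf P_{B_0}$. Taking expectations proves the lemma. ∎

### 3.3 Removing the angle

Put $w_y=\sum_x(1+|x-y|^2)|G(x,y)|^2$.

**Lemma 4.** $\mathbf Ew_0\le C\,\mathbf E[\theta_0^2w_0]$.

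*Proof.* Write $\mathfrak w=\mathbf Ew_0<\infty$ and $\mathfrak g=\mathbf E[\theta_0^2w_0]$. By stationarity, neither changes if $0$ is replaced by another site. Let $B$ be $B_0$ enlarged by two layers. For $y\in B$, $w_y$ is comparable to $\|u_y\|_*^2$, where $\|u\|_*^2=\sum_x(1+|x|^2)|u(x)|^2$.

*Step 1: varying $v$.* Freeze all potentials except $v$. Bisect $I$ repeatedly, stopping at an interval $I'$ when $|I'|\le\min_{v\in I'}\min(1,|v-a_0|)$. This gives a finite partition. On each piece, $|m|$ varies by at most a factor $2$, and $|I'|\asymp(1+|m|)^{-1}$. By (3.1), $w_0$ and $|G(0,y)|$ also vary by bounded factors on $I'$.

We have $|m(v)-m(v')|=|v-v'||m(v)||m(v')|$. So for any fixed vectors $b_1,b_2$ in a normed space,
$$\|b_1+mb_2\|\ge c\,\frac{|m|^2}{1+|m|}\|b_2\|$$
on $I'$, outside a subinterval of length $|I'|/10$. Apply this twice to (3.1). For each $y\in B\setminus\{0\}$, on at least four fifths of $I'$,
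$$w_y\ge c\frac{|G(0,y)|^2}{(1+|m|)^2}\,w_0,\qquad|G(y,y)|\ge c\frac{|G(0,y)|^2}{1+|m|}.\tag{3.6}$$

Integrating the first inequality gives $\mathbf E[w_0|G(0,y)|^2(1+|m|)^{-2}]\le C\mathfrak w$. Thus, for a large constant $M_1$, the event
$$\Omega_1=\Big\{\max_{y\in B}|G(0,y)|>M_1(1+|m|)\Big\}$$
satisfies $\mathbf E[w_0;\Omega_1]\le\mathfrak w/4$.

Let primes refer to an independent resampling of the potential in $B$. The resolvent identity gives
$$u_0=u_0'+\sum_{y\in B}(V'(y)-V(y))\,G(y,0)\,u_y'.$$
Take norms and average over $V'$. Off $\Omega_1$ we obtain
$$w_0\le C(1+|m|)^2Z,\qquad Z=\sum_{y\in B}\mathbf E_Bw_y.\tag{3.7}$$
Here $Z$ is independent of $V|_B$, and $\mathbf EZ=|B|\mathfrak w$.

*Step 2: large $|m|$.* If $\operatorname{dist}(V(y),\partial I)\ge1/|G(y,y)|$, then $a_y$ lies in the disc with diameter $I$, so $\theta_y\ge\pi/2$.

The equation $(H-z)\psi=0$ holds at the two sites $(\pm1,0,\dots,0)$, and $\psi(0)=1$. Hence there are sites $y_+,y_-$, with positive and negative first coordinate respectively, such that $|y_\pm|\le2$ and $|\psi(y_\pm)|\ge c$. They can be chosen independently of $v$. Consider a piece $I'$ on which $|m|\ge1$ somewhere. For each $y\in\{y_+,y_-\}$, (3.6) gives $w_y\ge cw_0$ and $|G(y,y)|\ge c|m|$ on four fifths of $I'$.

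Fix $C_1$ large. Suppose that $|m|\ge1$ and $\operatorname{dist}(V(y),\partial I)\ge C_1/|m|$ for some $y\in\{0,y_+,y_-\}$. If $y=0$, then $\theta_0\ge\pi/2$. Otherwise $\theta_y\ge\pi/2$ on those four fifths of $I'$, and so $\int_{I'}w_0\,dv\le C\int_{I'}\theta_y^2w_y\,dv$. All such configurations therefore contribute at most $C\mathfrak g$ to $\mathfrak w$.

In the remaining configurations with $2^k\le|m|<2^{k+1}$, three distinct sites of $B$ have potentials within $C_12^{-k}$ of $\partial I$. This has $\mathbf P_B$-probability $O(2^{-3k})$. By (3.7), their contribution off $\Omega_1$ is $O(2^{-k})\mathfrak w$. So for a large constant $M_2$,
$$\mathbf E[w_0;\ \Omega_1^c,\ |m|>M_2]\le C\mathfrak g+\mathfrak w/4.\tag{3.8}$$

*Step 3: bounded $|m|$.* Freeze the potential outside $B$. With $T$ as in (3.5), put $D=\det T$ and $N_y=Du_y$. The vector $u_y$ is the image of $T^{-1}\delta_y$ under a linear map independent of $V|_B$. So $D$ and $N_y$ are polynomials in $V|_B$ of degree at most $|B|$.

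Let $[\![\,\cdot\,]\!]$ be the supremum norm over $I^B$, using $\|\cdot\|_*$ for vectors. The Remez inequality [BG] states that a nonzero polynomial $f$ of degree at most $|B|$ satisfies
$$\mathbf P_B\big(\|f\|\le\tau[\![f]\!]\big)\le C\tau^{1/|B|}.\tag{3.9}$$
The vector-valued case follows from the real scalar case by applying a norming functional. Consequently $[\![ff']\!]\ge c[\![f]\!][\![f']\!]$ when $f$ is scalar. Markov's inequality gives $[\![\partial f]\!]\le C[\![f]\!]$.

On $\Omega_1^c\cap\{|m|\le M_2\}$, (3.7) gives $w_0\le CZ$. Split this event according to whether $|D|\le\tau[\![D]\!]$, and choose $\tau$ small. By (3.9),
$$\mathbf E[w_0;\ \Omega_1^c,\ |m|\le M_2]\le\mathfrak w/4+C\,\mathbf E\frac{[\![N_0]\!]^2}{[\![D]\!]^2}.\tag{3.10}$$

*Step 4: $[\![N_0]\!]\le C[\![N_y]\!]$ for all $y\in B_0$.* Let $x,y\in B_0$ be neighbours. Let the potential on $B$ range over the complex polydisc $|V(\cdot)+iM|\le1$, with $M$ a large constant. Then $\|T^{-1}\|\le1/(M-1)$.

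Put $f=T^{-1}\delta_x$. The rows of $Tf=\delta_x$ at $y$ and at its neighbours do not involve $\Sigma$. They give first $|f(x)|=M^{-1}+O(M^{-2})$, and $f=O(M^{-2})$ at the other neighbours of $y$. The row at $y$ then gives $|f(y)|=M^{-2}+O(M^{-3})$.

So the scalar polynomial $N_x(y)$ satisfies $|N_x(y)|\ge c|D|$ on the polydisc. Norms on a finite-dimensional space are equivalent, hence $[\![N_x(y)]\!]\ge c[\![D]\!]$.

With $\partial=\partial/\partial V(x)$, the identity $\partial u_y=-G(x,y)u_x$ reads
$$N_x(y)\,N_x=N_y\,\partial D-D\,\partial N_y.$$
Therefore $[\![D]\!][\![N_x]\!]\le C[\![D]\!][\![N_y]\!]$. Iterating along a path in $B_0$ proves the claim.

*Step 5: conclusion.* By Lemma 3, some $y\in B_0$ has $\mathbf P_B(\theta_y\ge c)\ge c$. By (3.9), $\|N_y\|_*\ge c'[\![N_y]\!]$ on at least half of this event. With Step 4 this gives
$$\frac{[\![N_0]\!]^2}{[\![D]\!]^2}\le C\sum_{y\in B_0}\mathbf E_B[\theta_y^2w_y].$$
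Add the contribution of $\Omega_1$ to (3.8) and (3.10). We get $\mathfrak w\le\frac34\mathfrak w+C\mathfrak g$. ∎

### 3.4 A differential inequality

Lemmas 2 and 4, together with $\|u_0\|\le1/\eta$, give
$$\mathcal M\le C\mathcal D+C\eta^{-2}\qquad(E\in J').\tag{3.11}$$
Choose a Lipschitz function $\vartheta$ with $1_J\le\vartheta\le1_{J'}$. The convolution identity for Poisson kernels, and the bound $|t-E|R(t)\le1/(2\eta)$, give
$$\frac{2\eta^3}\pi\int\vartheta(E)R(s)R(t)\,dE=\vartheta(t)\,(1-\Theta)+O(\eta),\tag{3.12}$$
uniformly in $s,t$.

Put $\Psi(\eta)=\int\vartheta(t)(1-\Theta)\,d\rho$. Then $\eta\Psi'(\eta)=2\int\vartheta(t)\,\Theta(1-\Theta)\,d\rho$. Integrating (3.11) against $\vartheta$ therefore yields
$$\eta\Psi'(\eta)\ge\delta\,\Psi(\eta)-C\eta$$
for some $\delta\in(0,\frac12]$. Thus $(\eta^{-\delta}\Psi)'\ge-C\eta^{-\delta}$. Integration over $[\eta,1]$ gives
$$\Psi(\eta)\le C\eta^\delta.$$
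By (3.12), this is the first bound in (a).

For a $C^1$ function $f_1$, polynomial approximation gives
$$\mathbf E\||X|f_1(H)\delta_0\|^2=\int\Big|\frac{f_1(s)-f_1(t)}{s-t}\Big|^2d\rho.$$
Take $f_1(s)=e^{-i\tau s}f(s)$ with $|\tau|\ge1$. The difference quotient is bounded by $C_f+|f(t)|\min(|\tau|,2/|s-t|)$. So the integral is at most $C_f(1+\tau^2\Psi(1/|\tau|))$, which proves the second bound.

Finally, $\int_{\mathbb R}\|G\delta_0\|^2dE=\pi/\eta$. By (a) and Cauchy–Schwarz,
$$\int_J\sum_r|r|\,\mathbf E|G(r,0)|^2dE\le C\eta^{-2+\delta/2},\qquad\int_J\Xi(E)\,dE\le C\int_0^1\eta^{-1+\delta/4}d\eta<\infty.$$
Lemma 1 now gives (b). ∎

## 4. Proof of Theorem 2

### 4.1 The velocity and the choice of energy

Let $X(t)=e^{itH}Xe^{-itH}$, and put
$$Q^T=\frac{X(T)-X}T=\frac1T\int_0^Te^{itH}Ae^{-itH}dt,\qquad Y^T=\frac1T\int_0^T(X(t)-X)\,dt.$$
Their components belong to $\mathcal A$, and
$$A=Q^T-i[H,Y^T].\tag{4.1}$$

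By von Neumann's ergodic theorem, $Q_j^T\to Q_j$ in $\|\cdot\|_{\mathcal T}$. The $Q_j$ are bounded, self-adjoint, and commute with $H$. They also commute with each other. Indeed, along a subsequence, almost surely $X_j(T)f/T\to Q_jf$ for all finitely supported $f$, and $\langle X_j(T)f,X_k(T)f'\rangle$ is symmetric in $j,k$.

Write
$$g=g_\eta=\eta G(E+i\eta),\qquad U=1+2ig,\qquad[B]_E=\limsup_{\eta\to0}\eta^{-1/2}\|Bg\|_{\mathcal T}.$$
The quantity $\eta^{-1}\|Bg\|_{\mathcal T}^2$ is $\pi$ times the Poisson integral of a measure of mass $\|B\|_{\mathcal T}^2$. Hence $\int[B]_E^2\,dE\le\pi\|B\|_{\mathcal T}^2$.

Put $B_v=|v\cdot Q|^{1/2}$. Almost every $E$ has the following four properties.

- **(R1)** For every continuous $f$, the function $s\mapsto\mathcal T(f(Q)P_s)$ is differentiable at $E$. Its derivative is $\int f\,d\mu$, for a finite, compactly supported positive measure $\mu$.
- **(R2)** $\inf_T\sum_j[Q_j^T-Q_j]_E=0$.
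- **(R3)** For each $v\in\mathbb Q^d$, $\inf[B_v-\widetilde B]_E=0$, where $\widetilde B$ runs over the Fejér means of $B_v$.
- **(R4)** For each $v\in\mathbb Q^d$ and each $x$, the variable $p_v(x,\eta)=\eta^{-1}\|gB_v\delta_x\|^2$ almost surely has a finite limit $p_v(x)$ as $\eta\to0$.

For (R1), apply Lebesgue's differentiation theorem to a countable dense set of $f$ containing $1$. Properties (R2) and (R3) follow from the integral bound above. Property (R4) follows from the existence of boundary values of Poisson integrals and Fubini's theorem.

Fix such an $E$, and shift $H$ so that $E=0$. Then $F(v):=F_E(v)=\int|v\cdot q|\,d\mu(q)$. By (R1), $\mathcal T(1_{[-r,r]}(H))\le Cr$, so $\|g\|_{\mathcal T}^2\le C\eta$. Moreover,
$$\eta^{-1}\mathcal T\big(f(H/\eta,Q)\big)\to\iint f(\lambda,q)\,d\lambda\,d\mu(q)\tag{4.2}$$
for continuous $f=O((1+\lambda^2)^{-1})$. Indeed, (R1) gives this for the indicator of a bounded interval in $\lambda$ times a continuous function of $q$, and the bound $Cr$ controls the tails. Fatou's lemma now gives $\mathbf Ep_v(0)\le\pi F(v)$.

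We use two standard facts about Lipschitz domains. First, for $1\le\ell\le L$ there are $O(\ell L^{d-1})$ lattice points within distance $\ell$ of $L\partial\Gamma$. Second, as $y\to0$,
$$|\Gamma\triangle(\Gamma+y)|=\int_{\partial\Gamma}|\mathbf n\cdot y|\,d\sigma+o(|y|)$$
(see [Ga]). Put
$$N=2\pi\int_{\partial\Gamma}F(\mathbf n)\,d\sigma.$$
In §§4.2–4.3, limits are taken along any sequence with $\eta\to0$ and $\eta L\to\infty$.

### 4.2 Two matching estimates

**Lemma 5.** *For each $n\ge1$, $L^{1-d}\,\mathbf E\|[\chi,U^n]\|_2^2\to nN$.*

*Proof.* Fix $\zeta\in\mathbb R^d$, and put
$$g_1=\alpha_{\eta\zeta}(g)=(H/\eta+\zeta\cdot A+O(\eta)-i)^{-1},\qquad g_2=(H/\eta+\zeta\cdot Q-i)^{-1}.$$
By (4.1),
$$g_2-g_1=g_1\big(\zeta\cdot(Q^T-Q)-i[H,\zeta\cdot Y^T]+O(\eta)\big)g_2.$$
Here $g_1H$ and $Hg_2$ have norm $O(\eta)$. Also $\|g_1\|_{\mathcal T}=\|g\|_{\mathcal T}$, and $g_2$ equals $g$ times a uniformly bounded operator. So (R2) gives $\|g_1-g_2\|_{\mathcal T}=o(\eta^{1/2})$.

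Let $B=U^n-1=f(H/\eta)$, where
$$f(\lambda)=\Big(\frac{\lambda+i}{\lambda-i}\Big)^n-1=\int_0^\infty\check f(t)e^{-it\lambda}dt.$$
Consider the measures $\nu_\eta=\eta^{-1}\sum_r\mathbf E|B(r,0)|^2\delta_{\eta r}$ on $\mathbb R^d$. Since $B$ is a polynomial in $g$ without constant term, the previous estimate and (4.2) give
$$\int e^{-i\zeta\cdot x}d\nu_\eta=\eta^{-1}\mathcal T(B^*\alpha_{\eta\zeta}(B))\to\iint\overline{f(\lambda)}f(\lambda+\zeta\cdot q)\,d\lambda\,d\mu=2\pi\iint|\check f(t)|^2e^{-it\zeta\cdot q}dt\,d\mu.$$
So $\nu_\eta$ converges weakly to the image of $2\pi|\check f(t)|^2dt\,d\mu(q)$ under $(t,q)\mapsto tq$. The second moments $\eta\sum_j\|[X_j,B]\|_{\mathcal T}^2$ of $\nu_\eta$ are bounded, because $[X_j,g]=-i\eta^{-1}gA_jg$.

We have $n_\Lambda(r)=L^d|\Gamma\triangle(\Gamma+r/L)|+O(L^{d-1})$. Hence
$$L^{1-d}\eta\,n_\Lambda(r)=\int_{\partial\Gamma}|\mathbf n\cdot\eta r|\,d\sigma+o(1),$$
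uniformly for bounded $\eta r$. The left side is always at most $C|\eta r|$. By (2.4), the required limit equals $N\int t|\check f(t)|^2dt$. Finally,
$$2\pi\int t|\check f|^2dt=i\int\bar ff'\,d\lambda=\int\frac{2n}{1+\lambda^2}\,d\lambda=2\pi n.\qquad∎$$

**Lemma 6.** *We have $\mathbf E\big(L^{1-d}\|[\chi,U]\|_1-N\big)_+\to0$. If all $p_v$ vanish almost surely, the same holds with $0$ in place of $N$.*

*Proof.* For $B,B'\in\mathcal A$ and deterministic $c\in\ell^1(\mathbb Z^d)$, decomposition into rank-one operators gives
$$\mathbf E\|B\,c(X)B'\|_1\le\|c\|_{\ell^1}\|B\|_{\mathcal T}\|B'\|_{\mathcal T}.\tag{4.3}$$

Fix $\varepsilon>0$. Let $\kappa$ be a smooth, compactly supported probability density. Put $\kappa_\ell=\ell^{-d}\kappa(\cdot/\ell)$ and $a=1_{L\Gamma}*\kappa_\ell$. Write $Z\approx Z'$ if
$$\limsup_{\ell\to\infty}\ \limsup_{L,\eta}\ L^{1-d}\,\mathbf E\|Z-Z'\|_1\le C\varepsilon,$$
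with $C$ independent of $\varepsilon$. Each approximation below is an application of (4.3).

Since $\|\chi-a\|_{\ell^1}=O(\ell L^{d-1})$ and $\|g\|_{\mathcal T}\to0$,
$$[\chi,U]\approx2i[a,g]=\frac2\eta\,g\,i[H,a]\,g.$$
By Taylor's formula, $i[H,a]$ equals $\nabla a\cdot A$ plus lattice shifts whose coefficients have $\ell^1$ norm $O(L^{d-1}/\ell)$. Also
$$\nabla a(x)=-L^{d-1}\int_{\partial\Gamma}\mathbf n(y)\,\kappa_\ell(x-Ly)\,d\sigma(y).$$

Partition $\partial\Gamma$ into finitely many measurable sets $\Gamma_v$, indexed by rational vectors $v$, with $|\mathbf n+v|\le\varepsilon$ on $\Gamma_v$. Put $c_v(x)=L^{d-1}\int_{\Gamma_v}\kappa_\ell(x-Ly)\,d\sigma(y)$. Then $\sum_v\|c_v\|_{\ell^1}\le CL^{d-1}$, and the discrete gradient of $c_v$ has $\ell^1$ norm $O(L^{d-1}/\ell)$. We obtain
$$[\chi,U]\approx\frac2\eta\sum_vg\,c_v\,(v\cdot A)\,g.$$

We may replace $A$ by $Q$ here. To see this, choose $T$ by (R2) and use (4.1). With $Y=v\cdot Y^T$, the commutator term is
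$$gc_v[H,Y]g=(gH)c_vYg-g[H,c_v]Yg-gc_vY(Hg).$$
Its expected trace norm is at most $C_TL^{d-1}(\eta^{3/2}+\eta/\ell)$.

Next write $v\cdot Q=B_vB_v'$, where $B_v'=B_v\operatorname{sgn}(v\cdot Q)$ commutes with $g$. We may move $B_v$ to the left of $c_v$. Indeed, (R3) lets us replace $B_v$, on either side of $c_v$, by a self-adjoint $\widetilde B$ of finite range. The commutator $[c_v,\widetilde B]$ involves only discrete gradients of $c_v$. Thus
$$[\chi,U]\approx\frac2\eta\sum_{v,x}c_v(x)\;gB_v|\delta_x\rangle\langle\delta_x|B_v'g.$$

The term $(v,x)$ has rank at most one and trace norm $2c_v(x)p_v(x,\eta)$. Call a nonzero term bad if $p_v(x,\eta)>p_v(x)+\varepsilon$. For fixed $\ell$, (R4) and stationarity show that the expected number of bad terms is $o(L^{d-1})$.

If a contraction equals $Z_1+Z_2$, its trace norm is at most $\|Z_1\|_1+\operatorname{rank}Z_2$. Take $Z_2$ to be the sum of the bad terms. Up to the errors already allowed,
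$$\|[\chi,U]\|_1\le2\sum_{v,x}c_v(x)\,p_v(x).$$
By the mean ergodic theorem, $\sum_x\kappa_\ell(x-y)p_v(x)\to\mathbf Ep_v(0)$ in $L^1$ as $\ell\to\infty$, uniformly in $y$. So the right side, divided by $L^{d-1}$, is $L^1$-close to
$$2\sum_v\sigma(\Gamma_v)\,\mathbf Ep_v(0)\le N+C\varepsilon.$$
Both assertions follow. ∎

For almost every $E$ outside the essential support of the absolutely continuous spectrum, all $p_v$ vanish almost surely. Since $\|[\chi,U]\|_2^2\le\|[\chi,U]\|_1$, Lemmas 5 and 6 then give $N=0$. Taking $\Gamma$ to be a ball proves the last assertion of Theorem 2.

### 4.3 All moments at one scale

Our reference model is $H^0=-i\,d/dx$ on $L^2(\mathbb R)$, with $\chi^0=1_{x>0}$. The kernel of $g^0_\eta=\eta(H^0-i\eta)^{-1}$ is $i\eta e^{-\eta(x-y)}1_{x>y}$. The unitary $U^0=1+2ig^0_\eta$ maps $L^2(\mathbb R_+)$ onto the orthogonal complement of $e^{-\eta x}$ in $L^2(\mathbb R_+)$.

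**Lemma 7.** *If $f_1,\dots,f_{2k}$ are analytic near the unit circle, then*
$$L^{1-d}\operatorname{tr}\prod_i[\chi,f_i(U)]\to N\operatorname{tr}\prod_i[\chi^0,f_i(U^0)]\qquad\text{in }L^1(\mathbf P).$$

*Proof.* Put $D=U\chi U^*-\chi$, $D_j=U^jDU^{-j}$, and
$$C_n=U^n\chi U^{-n}-\chi=\sum_{j=0}^{n-1}D_j.$$
These are self-adjoint contractions. By Lemmas 5 and 6, $L^{1-d}\|D\|_1\to N$ in $L^1$, and
$$\sum_{j=0}^{n-1}\big(\operatorname{tr}|D_j|-\operatorname{tr}C_nD_j\big)=n\|D\|_1-\|C_n\|_2^2$$
has expectation $o(L^{d-1})$. Each summand is nonnegative. Furthermore,
$$\big\|C_nD-|D|\big\|_2^2\le\big\|(C_n-\operatorname{sgn}D)|D|^{1/2}\big\|_2^2\le2(\operatorname{tr}|D|-\operatorname{tr}C_nD).$$
Since $\operatorname{rank}D=O(L^{d-1})$, we conclude that $\mathbf E\|C_nD-|D|\|_1=o(L^{d-1})$ for every $n\ge1$.

The case $n=1$ gives $L^{1-d}\operatorname{tr}D^{2k}\to N$ in $L^1$. Subtracting consecutive values of $n$, and taking adjoints, gives $\mathbf E\|DU^nD\|_1=o(L^{d-1})$ for $n\ne0$. Hence, in $L^1$,
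$$L^{1-d}\operatorname{tr}\big(DU^{n_1}\cdots DU^{n_{2k}}\big)\to N\,1_{\{n_1=\dots=n_{2k}=0\}}.$$
In the reference model, the same trace equals the indicator exactly.

Each $[\chi,U^n]$ is a linear combination of operators $U^aDU^b$, with the same coefficients in both models. This proves the lemma for Laurent polynomials. The bound $\|[\chi,U^n]\|_1\le C|n|L^{d-1}$ extends it to analytic $f_i$. ∎

### 4.4 Summing over scales

Put
$$M(t)=\frac2\pi\,i[\chi,\operatorname{Re}g_{e^{-t}}],\qquad K=\int_0^{\log L}M(t)\,dt=K_{1/L}-K_1.$$
Then $\|K\|\le1$ and $\|K\|_1\le CL^{d-1}\log L$. By (2.3) and (2.4), $\mathbf E\|[\chi,G]\|_1\le C(L^{2d-1}/\eta)^{1/2}$. Integrate this over $\eta<1/L$, and integrate (2.3) over $\eta>1$. With (2.1) we get
$$\mathbf E|S_\Lambda-\mathcal S(K)|\le CL^{d-1}.\tag{4.4}$$

Different scales are almost orthogonal: for $0\le t,t'\le\log L$,
$$\mathbf E\|M(t)M(t')\|_1\le CL^{d-1}e^{-|t-t'|/4}.\tag{4.5}$$
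To prove this, assume $\eta=e^{-t}\ge\eta'=e^{-t'}$, and put $\ell=(\eta\eta')^{-1/2}$. Let $b(x)=\min(1,d(x)/\ell)$, where $d(x)$ is the distance from $x$ to the endpoints of the boundary edges of $\Lambda$.

Since $[H,\chi]b=0$, we have $[\chi,g]b=\eta^{-1}[\chi,g][b,H]g$, and likewise for $g^*$. So $\|M(t)b\|_1\le CL^{d-1}/(\eta\ell)$.

The function $1-b$ is supported on $O(\ell L^{d-1})$ sites, so $\mathbf E\|(1-b)M(t')\|_2^2\le C\ell L^{d-1}\eta'$. The rank bound gives $\mathbf E\|(1-b)M(t')\|_1\le CL^{d-1}(\ell\eta')^{1/2}$. Together these prove (4.5).

Expand $\operatorname{tr}K^{2k}$ as an integral of $\operatorname{tr}M(t_1)\cdots M(t_{2k})$. Put $t_1=s\log L$ with $0<s<1$, and fix the differences $t_i-t_1$. With $\eta=e^{-t_1}$, each $\operatorname{Re}g_{e^{-t_i}}$ is a fixed function of $U$, analytic near the circle. So Lemma 7 applies. Estimate (4.5) permits dominated convergence in $s$ and in the differences.

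In the reference model, with $e_t^\pm=\sqrt{2\eta}\,e^{-\eta|x|}1_{\pm x>0}$ and $\eta=e^{-t}$,
$$M^0(t)=-\frac1{2\pi}\big(|e_t^+\rangle\langle e_t^-|+|e_t^-\rangle\langle e_t^+|\big),\qquad\langle e^\pm_t,e^\pm_{t'}\rangle=\operatorname{sech}\frac{t-t'}2.$$
The model trace is therefore $2\prod_i\frac1{2\pi}\operatorname{sech}\frac{t_i-t_{i+1}}2$, with cyclic indices. The Fourier transform of $\frac1{2\pi}\operatorname{sech}\frac t2$ is $\operatorname{sech}\pi\xi$. Hence
$$\frac{\operatorname{tr}K^{2k}}{L^{d-1}\log L}\to\frac N\pi\int_{\mathbb R}\operatorname{sech}^{2k}(\pi\xi)\,d\xi\qquad\text{in }L^1.$$

The function $\varphi(s)/s$ is odd and continuous. So for any $\varepsilon>0$ there is an even polynomial $p$ with $|\varphi(s)-p(s)|\le\varepsilon|s|$ on $[-1,1]$. The bound on $\|K\|_1$ and (4.4) now give, in $L^1$,
$$\frac{S_\Lambda}{L^{d-1}\log L}\to\frac N{2\pi}\int\varphi(\operatorname{sech}\pi\xi)\,d\xi=\frac N{4\pi^2}\int_{\mathbb R}h\Big(\frac1{1+e^x}\Big)dx=\frac N{12},$$
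because the last integral equals $\pi^2/3$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let $\chi_+=1_{\{n\ge1\}}$.

**(a)** The proof of Lemma 5, with $|r|$ in place of $n_\Lambda(r)$, gives $\mathbf E\|[\chi_+,U]\|_2^2\to2\pi F_E(1)$ as $\eta\to0$.

Let $H_\pm$ be the restrictions of $H$ to $n\ge1$ and $n\le0$. Put $u_+=(H_+-z)^{-1}\delta_1$ and $u_-=(H_--z)^{-1}\delta_0$, and let $m_+=u_+(1)$, $m_-=u_-(0)$. Then
$$\chi_+G(1-\chi_+)=-\frac{u_+u_-^{\mathsf T}}{1-m_+m_-},\qquad\|u_\pm\|^2=\frac{\operatorname{Im}m_\pm}\eta.$$
Consequently
$$\|[\chi_+,U]\|_2^2=\frac{8\operatorname{Im}m_+\operatorname{Im}m_-}{|1-m_+m_-|^2}\le2.$$

We use Kotani's theorem [Ko, Si1]. For almost every $E$ with $\gamma(E)=0$, almost surely the limits $m_\pm(E+i0)$ lie in the open upper half-plane and satisfy $m_+\overline{m_-}=1$. The displayed quantity therefore tends to $2$, so $F_E(1)=1/\pi$. Theorem 2 gives the coefficient $\frac\pi6\cdot\frac2\pi=\frac13$.

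**(b)** By Oseledets' theorem, almost surely $H\psi=E\psi$ has two linearly independent solutions, one decaying exponentially at $+\infty$ and the other at $-\infty$. Joining them at $n$ gives $f_n\in\ell^2$ with $(H-E)f_n=\delta_n$. Thus $\|G(E\pm i\eta)\delta_n\|\le\|f_n\|$, and
$$\|[\chi_+,G]\|_1\le2\min(\|f_0\|\|f_1\|,\eta^{-2}).$$
By (2.2), $\xi=\|[\chi_+,1-2P_E]\|_1$ is almost surely finite. The indicator of $\Lambda$ is the difference of $\chi_+$ and its translate by $L$. By (2.1), $S_\Lambda$ is therefore at most the sum of two random variables distributed as $\xi$.

**(c)** Fix $E$ and let $\eta\le\lambda/2$. Let $Z$ be multiplication by $e^{-2\pi i(\omega+n\alpha)}$, and put $B=(\Delta-z+i\lambda)(\Delta-z-i\lambda)^{-1}$. Then $\|B\|\le1-c\eta$ and $V(1+Z)=-i\lambda(1-Z)$. This gives the standard expansion
$$G=(1+Z)\sum_{m\ge0}(-BZ)^m(\Delta-z-i\lambda)^{-1}.$$

In Fourier space, $B$ is multiplication by an even analytic function $b(k)$ without zeros. So $b'/b$ has mean zero, and its Fourier coefficients are $O(e^{-c|l|})$ uniformly in $\eta$. Since $\beta<\infty$, for small $\delta>0$ we have
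$$\Big|\sum_{j<m}\frac{b'}b(k+j\alpha)\Big|\le C\sum_{l\ne0}e^{-c|l|}\min\Big(m,\frac1{\operatorname{dist}(l\alpha,\mathbb Z)}\Big)\le Cm^{1-\delta}.$$

Up to sign, the $m$-th term of the series applied to $\delta_0$ has Fourier transform
$$e^{-2\pi im\omega}\,f(k+m\alpha)\prod_{j<m}b(k+j\alpha),$$
where $f$ is the symbol of $(\Delta-z-i\lambda)^{-1}$. These terms are orthogonal in $\omega$, and so are their $k$-derivatives. Therefore $\mathbf E\|G\delta_0\|^2\le C/\eta$ and
$$\mathbf E\|XG\delta_0\|^2\le C\sum_m(1-c\eta)^{2m}(1+m)^{2-2\delta}\le C\eta^{-3+2\delta}.$$
By Cauchy–Schwarz, $\Xi(E)<\infty$. The spectrum is $\mathbb R$, so Lemma 1 gives a finite positive limit. ∎
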